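# Oscillatory motions in the N-body problem for all masses, all negative energies and all angular momenta

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $N\ge4$ and arbitrary positive masses, we prove that the planar Newtonian $N$-body problem has collision-free oscillatory solutions at every negative energy and every angular momentum. On each such level they form a set of Hausdorff codimension at most one.

## 1. Introduction

A solution of the $N$-body problem is *oscillatory in the future* if it exists for all large $t$ and
$$\limsup_{t\to+\infty}\max_{i,j}|q_i-q_j|=\infty,\qquad \liminf_{t\to+\infty}\max_{i,j}|q_i-q_j|<\infty .$$
Oscillation in the past is defined in the same way. Chazy [C] introduced this class in 1922.

### Previous results

* **Restricted problems.** Oscillatory motions were constructed by Sitnikov [S], Moser [Mos], Llibre–Simó [LS] and Guardia–Martín–Seara [GMS], and for a restricted four-body problem by Seara–Zhang [SZ]. These proofs work close to an integrable limit. The proof in [CGMSZ] is computer assisted. Paradela and Terracini [PT] gave a non-perturbative proof for the restricted isosceles problem, valid for almost every angular momentum.
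* **Three positive masses.** Alekseev [Al] treated a symmetric problem with one small mass. Moeckel [Moe] treated an open set of masses and small angular momentum. Guardia, Martín, Paradela and Seara [GMPS] treated any masses that are not all equal, at large angular momentum.
* **Four or more positive masses.** Baldomá, Fontich and Martín [BFM] constructed parabolic orbits asymptotic to KAM tori. I know of no construction of oscillatory motions for general masses.
* **Abundance.** Arnold asked whether oscillatory motions have positive measure. Gorodetski and Kaloshin [GK] proved that they have full Hausdorff dimension in two restricted problems, for generic parameters in certain open sets. See also [GMP].

### New results

Fix the centre of mass at the origin. Let $\mathfrak M(h,c)$ be the level set of the planar problem with energy $h$ and angular momentum $c$. It has dimension $4N-6$.

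**Theorem A.** *Let $N\ge4$, let the masses be arbitrary positive numbers, and let $h<0$ and $c\in\mathbb R$.*

*(a) $\mathfrak M(h,c)$ contains uncountably many solutions, distinct modulo rotations and time shifts, that are oscillatory both in the past and in the future.*

*(b) The points of $\mathfrak M(h,c)$ whose solution is oscillatory in the future, and has one body arriving from infinity with positive speed in the past, form a set of positive $(4N-7)$-dimensional Hausdorff measure.*

*These solutions have no collisions.*

The range of $(h,c)$ is optimal. For $h\ge0$ the moment of inertia is convex in time, so no solution oscillates. Planar solutions are also spatial ones, so (a) holds in $\mathbb R^3$ for every angular momentum vector. The theorem does not cover $N=3$, and it does not answer Arnold's question.

The proof also gives the following result, previously known for $N=3$ [F1] and for planetary masses [Ar, F2, CP].

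**Theorem B.** *For $N\ge3$ and arbitrary masses, the planar problem has a set of positive measure of Diophantine invariant tori.*

### Plan and conventions

Let $M_2\le M_1$ be the two smallest masses, carried by "body 2" and "body 1". The other bodies form the *core*, of total mass $M_0$. Since $N\ge4$,
$$M_0\ge 2M_1\ge 2M_2. \tag{1.1}$$

We put the core near a very small KAM torus and let it carry almost all the energy. Whatever $(h,c)$ is, the core and bodies 1 and 2 then form nearly a three-body problem with zero angular momentum. That problem is not close to an integrable one. Section 2 shows that its parabolic manifolds nevertheless cross.

The finite size of the core makes the ellipse of body 1 precess. This gives KAM tori for the inner $N-1$ bodies (Section 3). Sections 4–6 turn the crossing into transverse connections between these tori, and Section 7 chains the connections using reversibility.

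The use of parabolic manifolds follows [Mos]. The use of triple collision is inspired by [Moe], and that of a merely topological crossing by [PT]. The final nesting is Arnold's transition-chain argument, applied to oscillatory motions in [GMSS].

We identify the plane with $\mathbb C$. The map $\mathsf R(q,\dot q)=(\bar q,-\bar{\dot q})$ reverses time and preserves $h$ and $c$. A map is *equivariant* if it commutes with $\mathsf R$ and with rotations.

## 2. Three bodies with zero angular momentum

In this section the core is a point mass, called body 0. Binary collisions are regularized.

### 2.1 Triple collision

Put the bodies on a line in the order $1,0,2$, and let $x_i$ be the distance from body 0 to body $i$. Call $x_1=0$ an L collision and $x_2=0$ an R collision. The Hamiltonian is
$$H=\frac{p_1^2}{2M_1}+\frac{p_2^2}{2M_2}+\frac{(p_1-p_2)^2}{2M_0}-\frac{M_0M_1}{x_1}-\frac{M_0M_2}{x_2}-\frac{M_1M_2}{x_1+x_2}.$$
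Let $\nu_i=M_0M_i/(M_0+M_i)$. In polar coordinates for the mass metric,
$$x_1=\frac{\varrho\sin\vartheta}{\sqrt{\nu_1}},\qquad x_2=\frac{\varrho\sin(\alpha-\vartheta)}{\sqrt{\nu_2}},\qquad \cos\alpha=\frac{\sqrt{\nu_1\nu_2}}{M_0}\in(0,\tfrac13].$$
The potential is $-U(\vartheta)/\varrho$, where $U$ is strictly convex with minimum at $\vartheta_0$. Put $v=\sqrt\varrho\,\dot\varrho$ and $v_0=\sqrt{2U(\vartheta_0)}$.

We recall McGehee's description [Mc2]. Zero-energy solutions satisfy
$$dv=\tfrac12\sqrt{2U-v^2}\,|d\vartheta|. \tag{2.1}$$
The angle $\vartheta$ is reflected at $0$ and $\alpha$, and otherwise turns only where $v^2=2U$. Modulo scaling, the only equilibria are the hyperbolic saddles $(\vartheta_0,\pm v_0)$.

At any energy, triple collision orbits tend to the saddle $(\vartheta_0,-v_0)$. A nearby orbit either does the same or, after rescaling, follows one of the two unstable branches of this saddle for as long as we wish. Call these *branch L* and *branch R*, according to the wall they move towards first.

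**Lemma 2.1.** *Branch L has one L collision and then an R collision. After that it has no further R collision, and body 2 escapes hyperbolically. Branch R begins with an R collision and later has a second one.*

*Proof.* Let $v_{LR}$ and $v_R$ be the values of $v$ at the first R collision on branches L and R. We show that they are defined and that
$$0<v_{LR}<-v_R. \tag{2.2}$$

*Upper bound.* On the expanding homothetic solution of zero energy, $p_i=a_i/\sqrt{x_i}$ with constants $a_i>0$. For signs $\epsilon_i$ put $S=2(\epsilon_1a_1\sqrt{x_1}+\epsilon_2a_2\sqrt{x_2})$. With $z_i=1/x_i$,
$$H(x,\nabla S)=(\text{linear in }z)-\epsilon_1\epsilon_2\frac{a_1a_2}{M_0}\sqrt{z_1z_2}-M_1M_2\frac{z_1z_2}{z_1+z_2}.$$
For equal signs this function of $z$ is convex, and strictly convex across rays. It vanishes together with its gradient on the ray $\vartheta=\vartheta_0$, because the graph of $\nabla S$ contains a zero-energy orbit over that ray. So it is positive off the ray. For opposite signs it is strictly larger, hence positive everywhere.

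Start at $\vartheta_0$ with both signs negative and follow the path of either branch up to its first R collision, flipping $\epsilon_1$ at the L wall. The function $\bar v(\vartheta)=S/(2\sqrt\varrho)$ starts at $-v_0$. It increases along the path, by convexity for equal signs and term by term for opposite signs. Its final value is $v_*$ for branch L and $-v_*$ for branch R, with the same $v_*\in(0,v_0)$.

Positivity of $H(x,\nabla S)$ says that $\bar v$ is a strict supersolution of (2.1). Suppose a branch reached $\bar v$ at some point. It would then lie above $\bar v$ at all earlier points, and every solution between the two would come from the saddle. This is impossible, since the unstable manifold is one-dimensional. Hence $v_{LR}<v_*<-v_R$.

*Lower bound.* Put $\phi=\vartheta-\alpha/2$, $s=\sin\frac\alpha2$, $\bar c=\cos\frac\alpha2$ and $z=\sin\phi/s$. Then $\frac13\le s^2<\frac12$. Up to a constant factor,
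$$U=\frac{\cos\phi-k\bar cz}{1-z^2}+U_3(\phi),\qquad k=\frac{M_1\sqrt{\nu_1}-M_2\sqrt{\nu_2}}{M_1\sqrt{\nu_1}+M_2\sqrt{\nu_2}}\in[0,1],$$
where $U_3$ comes from the pair $(1,2)$ and is convex. By (1.1),
$$M_0\Big(\frac{M_1}{x_1}+\frac{M_2}{x_2}\Big)\ge\frac{4M_0\sqrt{M_1M_2}}{x_1+x_2}\ge\frac{8M_1M_2}{x_1+x_2}.$$
So $U_3(0)\le\frac18$ and $\min U\le\frac98$. Also
$$|U_3'(0)|=U_3(0)\,\frac{\bar c}{s}\,\frac{\sqrt{\nu_1}-\sqrt{\nu_2}}{\sqrt{\nu_1}+\sqrt{\nu_2}}\le\frac{k\bar c}{8s}.$$
Since $|\phi|\le s|z|/(1-z^2)$, for $z\le0$ we obtain
$$U-U|_{\phi=0}\ \ge\ \frac{\cos\phi-1+z^2+\frac78k\bar c|z|}{1-z^2}\ \ge\ \Big(1-\frac{s^2}2+\frac78k\bar c\Big)\frac{z^2\cos^2\phi}{1-z^2}.$$
The last step uses $1-s^2/(1+t)\ge(1-s^2/2)t^2$ for $t=\cos\phi\in[0,1]$, which follows from concavity of the difference. In particular $\vartheta_0\ge\alpha/2$.

Let $W=U/\min U$. Using $d\phi=s\,dz/\cos\phi$,
$$\frac12\int_0^{\vartheta_0}\sqrt{W-1}\,d\vartheta\ \ge\ \frac{\sqrt2}3\sqrt{\tfrac5{18}+0.238k}\ \ge\ 0.248+0.090k=:J_2 .$$
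Using $\sqrt{1-t}+\sqrt{1+t}\ge2-(2-\sqrt2)t^2$ with $t=k\bar c|z|/\cos\phi\le k|z|$,
$$\frac12\int_0^\alpha\sqrt W\,d\vartheta\ \ge\ \frac{\sqrt2\,\pi}{3\sqrt3}\Big(1-\frac{2-\sqrt2}4k^2\Big)\ \ge\ 0.855-0.126k=:J_1 .$$
Moreover $\sin J_1\ge0.754-0.088k$. By concavity, each of these linear bounds need only be checked at $k=0$ and $k=1$. Thus $J_2+\sin J_1>1$.

Suppose $v_{LR}\le0$. Then $u=v/v_0$ stays in $[-1,0]$ up to the R collision, and $du=\frac12\sqrt{W-u^2}\,|d\vartheta|$. From $W-u^2\ge W-1$ we get $u\ge J_2-1$ at the L wall. From $W-u^2\ge W(1-u^2)$, the function $\arcsin u$ then gains at least $J_1$ on the way to the R wall. So $1-J_2\ge\sin J_1$, a contradiction. This proves (2.2).

*Conclusion.* Solutions of (2.1) leaving the R wall are ordered. By time reversal, the one starting at $-v_R$ tends directly to $(\vartheta_0,v_0)$, and the one starting at $-v_{LR}$ does so after one L collision.

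By (2.2), branch L lies strictly between these two. It therefore crosses $\vartheta_0$ once and reaches $v_0$ before it can return. From then on $v>v_0$, so it cannot cross $\vartheta_0$ or approach a saddle. By Chazy's classification at zero energy [C], it is hyperbolic–elliptic, with bound pair $(0,1)$.

Branch R lies below both solutions. It crosses $\vartheta_0$ twice and reaches the R wall again. ∎

### 2.2 The parabolic manifolds cross

Now take the planar problem with energy $-1$ and angular momentum $0$. Let $x$ be the position of body 1 relative to body 0. Let $r$ be the distance from their centre of mass to body 2, and $p$ its conjugate momentum. We use the frame in which body 2 lies in the positive real direction from that centre.

Let $(\ell,L,g,G)$ be the Delaunay variables of $x$, with $G$ signed, and let $K(L)$ be its Kepler energy. Define $L_0$ by $K(L_0)=-1$, and put $E=-1-K(L)$ and $b=(g,G)$. The collinear problem is $b=0$. For large $r$ and $|E|\le\frac12$ the Hamiltonian is
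$$K(L)+\frac{p^2}{2m}-\frac\kappa r+\frac{G^2}{2mr^2}+O(r^{-3}),$$
with constants $m,\kappa>0$. In this region, for small $b$,
$$\dot p=-\kappa r^{-2}+O(r^{-3}),\qquad \dot E=O(r^{-3}),\qquad |\dot b|\le Cr^{-2}|b| . \tag{2.3}$$
For the last bound, note that $|\operatorname{Im}x|\le C|b|$. The tidal force is $O(|x|r^{-3})$ and its torque is $O(|x||b|r^{-3})$. Since $|x||\dot x|$ is bounded, the Laplace vector changes at rate $O(|b|r^{-3})$. Finally, the frame turns at rate $O(|G|r^{-2})$.

On an arc where $r\ge R$ is monotone, (2.3) gives $\dot r^2\ge C^{-1}(1/r-1/r_{\max})$. On such an arc, therefore,
$$\int r^{-2}dt=O(R^{-1/2}),\qquad \Delta E=O(R^{-3/2}),\qquad |\Delta b|=O(R^{-1/2})|b|. \tag{2.4}$$

We use McGehee's stable manifold theorem [Mc1]. In the collinear problem, the orbits on which body 2 arrives or leaves parabolically form real-analytic surfaces $P^-$ and $P^+$. For large $r$, each meets the section of L collisions in a graph over $r$.

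**Lemma 2.2.** *There is a collinear orbit $\Gamma\subset P^-\cap P^+$, with one R collision, with the following property. Its neighbours in $P^-$ on one side escape hyperbolically, and those on the other side turn back after a long excursion.*

*Proof.* Parametrize the trace of $P^-$ on the section by $s\in[s_0,\infty)$. Between R collisions $r$ is concave, so each of these orbits reaches an R collision or a triple collision. Let $j(s)$ be the number of L collisions before the first such event. Then $j(s)\to\infty$ as $s\to\infty$.

Let $\mathcal B$ be the closed set of $s$ for which that event is a triple collision. The function $j$ is constant on each complementary interval, so $\mathcal B$ is unbounded. By Lemma 2.1, $j|_{\mathcal B}$ is locally constant. Near $s_1\in\mathcal B$, orbits following branch R have $j=j(s_1)$, and orbits following branch L have $j=j(s_1)+1$.

Since $j|_{\mathcal B}$ is not constant, some complementary interval $\mathcal J$ has endpoints with different values of $j$. Its orbits follow branch L near one end and branch R near the other.

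Let $\mathcal E\subset\mathcal J$ consist of the orbits that have no R or triple collision after their first R collision. This set is closed in $\mathcal J$, because both branches contain an R collision. Hyperbolic–elliptic escape is an open condition. So by Lemma 2.1, $\mathcal E$ contains a neighbourhood of the first end and misses a neighbourhood of the second.

On an orbit of $\mathcal E$, $r$ is eventually concave and positive. It must tend to infinity, since $\ddot r$ stays away from zero while $r$ is bounded. Energy conservation bounds $\min(x_1,x_2)$. The bounded distance is $x_1$, because bounded $x_2$ would force an R collision. So body 2 escapes.

Let $\Gamma$ be the inner endpoint of the component of $\mathcal E$ at the first end. It is not hyperbolic, so it is parabolic. It is not interior to $\mathcal E$, so by analyticity no other nearby orbit of $\mathcal J$ escapes parabolically without first turning back. Hyperbolic escape and turning back are both open conditions, and the claim follows. ∎

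### 2.3 Removing the collisions

**Proposition 2.3.** *There are $b_0=(g_0,G_0)$, $\eta>0$ and a compact set $\mathcal G\subset\{0<|G|<L_0\}$ containing $[G_0-\eta,G_0+\eta]$ with the following property. For every large $R$ there is $\Lambda_R$ such that the following holds.*

*Take any continuous path of incoming states on $\{r=R\}$, with $|b-b_0|\le\eta$ and $|E|\le R^{-5/4}$, along which $\ell$ changes by at least $\Lambda_R$. It has a subpath such that:*

* *all its orbits return to $r=R$ within time $\Lambda_R$, with $r$ and all mutual distances at least $1/\Lambda_R$;*
* *on return, $G\in\mathcal G$ and $|E|\le R^{-5/4}$;*
* *on return, $E=R^{-5/4}$ at one end of the subpath and $E=-R^{-5/4}$ at the other.*

*Proof.* Let $V$ be the two-dimensional space of solutions of the variational equation along $\Gamma$ normal to the collinear problem. By (2.4), the component $b$ has limits $b^\pm$ as $t\to\pm\infty$, and these are isomorphisms $V\to\mathbb R^2$.

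Near a collision of $\Gamma$, a planar orbit collides exactly when the pair has zero angular momentum at closest approach. In Levi-Civita coordinates this angular momentum is a multiple of $z\wedge z'$, with $z'\ne0$. Its linearization is therefore a nonzero linear form on $V$.

These countably many forms converge, at the two ends of $\Gamma$, to the $G$-components of $b^\pm$. Choose $\xi\in V$ on which none of the forms and neither limit vanishes. All of them are then bounded away from zero on a neighbourhood $V_1$ of $\xi$.

Fix $R_1$ so large that the relative errors in (2.4) are small compared with these bounds and with the size of $V_1$. Choose it so that $\Gamma$ is not at a collision when $r=R_1$. For small $\sigma>0$ put $b_0=\sigma b^-(\xi)$ and $\eta=\sigma R_1^{-1/2}$.

An orbit from the given path keeps $|G|\asymp\sigma$ until $r=R_1$. There $b/\sigma$ is the value of an element of $V_1$. Suppose that $(\ell,L)$ then lies in a small neighbourhood $\mathcal O$ of its value on $\Gamma$, chosen independently of $\sigma$. By smooth dependence on initial data, each encounter in $r\le R_1$ has angular momentum of size comparable to $\sigma$. The orbit leaves with $|G|\asymp|b|\asymp\sigma$, and this persists while $r$ increases. This defines $\mathcal G$ and bounds the distances from below.

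Choose an arc around $\Gamma$, inside $\mathcal O$, of the circle $P^-\cap\{r=R_1\}$. For small $\sigma$ and large $R$, the path transported to $r=R_1$ lies arbitrarily close to this circle. Indeed, by (2.4), every limit of its orbits is collinear and parabolic in the past.

Transport changes $\ell$ by an amount bounded in terms of $R$. So for large $\Lambda_R$, the retraction of the path onto the circle goes around it twice. Some subpath therefore stays near the chosen arc and runs from near one end to near the other.

Follow the orbits of this subpath outwards until $r=R$ or $p=0$. The final value of $E$ is continuous along the subpath. By Lemma 2.2 it exceeds a positive constant at one end. It is at most $-\kappa/(2R)$ whenever $p=0$ occurs first, which happens at the other end. Take a further subpath on which it runs between $\pm R^{-5/4}$. ∎

## 3. KAM tori for arbitrary masses

This section does not use (1.1). The small parameter is $\mu$.

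A function is *negligible* if it is $O(\mu^j)$ in every $C^i$ norm, for every $j$. We write $f_1\lesssim f_2$ if $f_1\le\mu^{-C}f_2$ for some $C$ and all small $\mu$. A quantity that is $\lesssim1$ is *moderate*.

Two further parameters, $\delta$ and $\gamma$, will be high powers of $\mu$. **The exponents $C$ never depend on these two powers.** Action domains are shrunk by small fixed amounts without comment.

Say that a system of bodies has *property (T)* if some collision-free region has analytic symplectic coordinates $(\theta_c,J)$, with $\theta_c$ in a torus and $J$ near $0$, such that:

* the Hamiltonian is $h_0+\omega_c\cdot J+\frac12AJ\cdot J+O(J^3)$, with $h_0<0$, $\omega_c$ Diophantine and $A$ constant;
* $\det\begin{pmatrix}A&\omega_c\\ \omega_c^{T}&0\end{pmatrix}\ne0$;
* $\mathsf R$ acts by $\theta_c\mapsto-\theta_c$, and rotations translate $\theta_c$.

We prove by induction that every system of at least three bodies has (T). Take a core that either has (T) or is a binary. For a binary use Delaunay variables: $\theta_c$ is the mean anomaly, $L_c+J$ is its action, and there is an extra pair $(g_c,G_c)$ with $0<G_c<L_c$. Entries in square brackets below occur only for a binary.

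Scale the size of the core by $\mu^2$, put $J=\mu^3y$, and add body 1 on an ellipse with $0<|G|<L$. This *inner system* has coordinates
$$\theta=(\theta_c,[g_c],\ell,g)\in\mathbb T^n,\qquad I=(y,[G_c],L,G)\in D,$$
where $D$ is any fixed finite union of compact boxes in the allowed range. The symplectic form is $\sum\mu^{e_i}dI_i\wedge d\theta_i$, with $e=(4,[1],0,0)$. After dropping the constant $\mu^{-2}h_0$,
$$H_{\rm in}=\mu\,\omega_c\cdot y+K(L)+\mu^4\big(\tfrac12Ay\cdot y+V_0\big)+O(\mu^6),$$
$$V_0=-M_1\sum_i m_i\frac{3(z_i\cdot x)^2-|z_i|^2|x|^2}{2|x|^5}.$$
Here $z_i$ are the unscaled positions in the core, relative to its centre of mass, at $J=0$.

In terms of the true anomaly $f$ and the eccentricity $\mathrm e$, the measure $|x|^{-3}d\ell$ is a constant times $L^{-3}|G|^{-3}(1+\mathrm e\cos f)\,df$. It annihilates second harmonics. So the average of $V_0$ over $\theta_c$ and $\ell$ is
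$$\bar V=-QL^{-3}|G|^{-3},\qquad Q>0.$$
The factor $Q$ is proportional to the mean moment of inertia of the core. For a binary, $Q=Q_0(5-3G_c^2/L_c^2)$.

**Lemma 3.1.** *There is an equivariant analytic symplectic map, $O(\mu)$-close to the identity on a fixed complex neighbourhood, after which $H_{\rm in}-\mathsf h(I)$ is negligible there, with*
$$\mathsf h=\mu\,\omega_c\cdot y+K(L)+\mu^4\big(\tfrac12Ay\cdot y+\bar V\big)+O(\mu^5).$$

*Proof.* Use Lie transforms, order by order in $\mu$.

First remove $\theta_c$. A term of order $\mu^j$, $j\ge4$, requires a generator of order $\mu^{j+3}$.

Next remove $\ell$. This requires generators of order $\mu^j$, and those with $j\le6$ do not depend on $y$. By rotation invariance, no angle then remains, except $g_c-g$ for a binary.

That last angle occurs only at orders $j\ge6$. For $j\le7$ the terms containing it do not depend on $y$, because the averaged quadrupole is free of angles for every $J$. Since $\partial_{G_c}\bar V\ne0$, generators of order $\mu^{j-3}$ remove these terms.

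Every generator used has vector field $O(\mu)$ and creates only terms of higher order. So the normal form exists to every finite order. Let the order tend to infinity slowly enough as $\mu\to0$. ∎

Put $\omega_i=\mu^{-e_i}\partial_{I_i}\mathsf h$ and $\varpi=\omega/\omega_\ell$. The frequencies have orders $\mu^{-3},[\mu^3],1,\mu^4$. Since $\omega_c$ is Diophantine, there is $\sigma_0>0$ such that
$$\|1/(k\cdot\omega)\|_{C^j}\le C_j\mu^{-4}\qquad\text{for }0<|k|\le\mu^{-\sigma_0}. \tag{3.1}$$

Consider the matrix $\begin{pmatrix}\partial_I\omega&\omega\\ \partial_I\mathsf h&0\end{pmatrix}$. Multiply its last column by $\mu^3$, and use the $\ell$-row to clear the $L$-entry of the last row. Then divide the last row by $\mu$, the $g$-row by $\mu^4$, and the $g_c$-row by $\mu^3$. As $\mu\to0$ the determinant tends to
$$\pm\det\begin{pmatrix}A&\omega_c\\ \omega_c^T&0\end{pmatrix}K''(L)\,\det D^2_{[G_c],G}\bar V .$$
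This is nonzero, because $\bar V_{GG}<0$ and, for a binary, $\bar V_{G_cG_c}>0$. Consequently:

$$(\mathsf h,\varpi)\text{ are coordinates on balls of radius }\mu^C,\text{ with moderate bounds in both directions.} \tag{3.2}$$

Fix a large number $q$, depending only on $n$, and put $\tau=n+(n+1)q$. For $\gamma\le\mu^5$ define
$$\mathcal C=\{I:\ |k\cdot\varpi(I)|\ge\gamma|k|^{-\tau}\text{ for all }k\ne0\}.$$
The next lemma is the smoothly interpolated KAM theorem (compare [Pö]). We prove it in order to control the dependence on $\mu$.

**Lemma 3.2.** *After a negligible smooth equivariant symplectic change of variables and a negligible change of $\mathsf h$, the function $H_{\rm in}-\mathsf h$ vanishes to infinite order on $\mathbb T^n\times\mathcal C$. Each of these invariant tori is analytic.*

*Proof.* Let the initial complex width be $2s$. Put
$$\varepsilon_0=\|H_{\rm in}-\mathsf h\|+e^{-1/\sqrt\mu},\qquad \varepsilon_j=\varepsilon_0^{(3/2)^j},$$
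$$N_j=4^j/\mu,\qquad s_j=s(1+2^{-j}),\qquad \rho_j=\mu^2\gamma N_j^{-\tau-1}.$$
At step $j$ the Hamiltonian is $\mathsf h_j+f_j$, with frequency map $\omega_j$. Let $D_j$ be the set of $I\in D_{j-1}$ such that $|k\cdot\omega_j(I)|\ge\mu\gamma|k|^{-\tau}$ for $0<|k|\le N_j$, starting from $D_{-1}=D$. Assume that $\mathsf h_j$ and $f_j$ extend holomorphically to
$$\{|\operatorname{Im}\theta|<s_j,\ \operatorname{dist}(I,D_j)<\rho_j\},$$
with $|f_j|\le\varepsilon_j$ there. The divisors keep half their lower bounds on this set.

Solve the homological equation for the modes $0<|k|\le N_j$. Take a smooth cutoff $\psi_j(I)$, equal to $1$ within $\rho_j/2$ of $D_j$ and supported within $\rho_j$. Apply the time-one map of $\psi_j$ times the solution, and set $\mathsf h_{j+1}=\mathsf h_j+\psi_j\langle f_j\rangle$. On the next domain the cutoff equals $1$, and Cauchy estimates give
$$|f_{j+1}|\le(2^j/\gamma)^C\big(\varepsilon_j^2+\varepsilon_je^{-N_j(s_j-s_{j+1})/2}\big)\le\varepsilon_{j+1}.$$

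The corrections have real $C^i$ norms at most $(2^j/\gamma)^{C_i}\varepsilon_j$. So they converge in $C^\infty$, and their sum is negligible. The final frequency map differs from $\omega_j$ by at most $\sqrt{\varepsilon_j}$. Hence the set $\mathcal C$ that it defines lies in every $D_j$.

On $\mathbb T^n\times\mathcal C$ all derivatives of $f_j$ tend to zero. For each $I\in\mathcal C$ the transformations converge holomorphically on $|\operatorname{Im}\theta|<s$. Every step is equivariant. ∎

By (3.2), the complement of $\mathcal C$ in a level of $\mathsf h$ has measure $\lesssim\gamma$.

Call $I\in\mathcal C$ *typical* if all the defining inequalities are strict and $\inf_k|k|^n|k\cdot\varpi(I)|>0$. On each level, almost every point of $\mathcal C$ is typical. Within distance $\rho$ of a typical point, only resonant strips with $|k|\ge\mathrm{const}\cdot\rho^{-1/(n+1)}$ occur. Summing their widths gives, for fixed $\mu$ and $\rho\to0$,
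$$\operatorname{meas}\big(B(I,\rho)\setminus\mathcal C\big)=O(\rho^q), \tag{3.3}$$
both in $D$ and in the level of $\mathsf h$.

*Completion of the induction.* In the coordinates of Lemma 3.1, with actions $\mu^{e_i}I_i$, one of the tori is a Lagrangian embedding $\theta\mapsto(\varphi(\theta),v(\theta))$. The map
$$(\theta,J)\mapsto\big(\varphi(\theta),\,v(\theta)+D\varphi^{-T}J\big)$$
is analytic, symplectic and equivariant. In these coordinates the quadratic part of the Hamiltonian is negligibly close to that of $\mathsf h$. One Birkhoff step replaces it by its average. By the determinant computed above, (T) holds for the enlarged system. This proves (T) for all systems of at least three bodies, and with it Theorem B. ∎

## 4. Long excursions

Return to the $N$-body problem, so that $n=2N-4$. Choose $D$ to contain a neighbourhood of $\{|y|\le3,\ L=L_0,\ G\in\mathcal G\}$, with $G_c$ in a fixed interval if it is present.

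By scaling, $\mathfrak M(h,c)$ is equivalent to $\mathfrak M(\mu^{-2}h_0-1,c_\mu)$ for some $c_\mu=O(\mu)$. We reduce by rotations using the frame of Section 2.2. The system becomes the level $H=-1$ of
$$H=H_{\rm in}+\frac{p^2}{2m}-\frac\kappa r+\frac{(c_\mu-\mathsf C(I))^2}{2mr^2}+r^{-3}W(\theta,I,1/r). \tag{4.1}$$
Here $\mathsf C$ is the inner angular momentum, which is affine in $I$. The function $W$ and its Hamiltonian vector field are bounded in each $C^j$, uniformly in $\mu$, because the structure of the core enters only at order $\mu^4$. The reversor is $(\theta,p)\mapsto(-\theta,-p)$.

From now on put $E(I)=-1-\mathsf h(I)$. It differs from the $E$ of Section 2 by $O(\mu)$. For $E<0$ define
$$T(E)=\pi\kappa\sqrt{m/2}\,|E|^{-3/2},\qquad \Theta(I)=T(E(I))\,\omega(I),\qquad \mathcal T(\theta,I)=(\theta+\Theta(I),I).$$
Thus $\mathcal T$ runs the inner system for one outer Kepler period, as in the Kepler map [Pe]. In suitable coordinates this description is exact.

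**Proposition 4.1.** *Let $p_0$ be a sufficiently high fixed power of $\mu$, and let $\gamma$ be a much higher one. Put $\mathcal N=\{(\theta,I):|E|<p_0^2/8m\}$. There are symplectic embeddings $\iota^+$ and $\iota^-=\mathsf R\iota^+\mathsf R$ of $\mathcal N$ onto sections of the flow in $\{H=-1\}$. They and their inverses have moderate $C^{12}$ bounds, and the following hold.*

1. *The point $\iota^\pm(\theta,I)$ has $p\sim\pm p_0$, $r\asymp p_0^{-2}$, actions $I+O(p_0^3)$, and angles $\theta\pm B(I)+o(1)$, for a function $B$.*
2. *If $E<0$ and $\operatorname{dist}(I,\mathcal C)<|E|^{2/3}$, the orbit of $\iota^+(\theta,I)$ reaches $r\asymp1/|E|$ and returns at $\iota^-\mathcal T(\theta,I)$.*
3. *If $E\ge0$ and $I\in\mathcal C$, then $r\to\infty$ and $p\to\sqrt{2mE}$ along the orbit of $\iota^+(\theta,I)$.*

*Proof.* **Step 1: averaging.** Call a family of functions *tempered* if its $C^j$ norms are at most $C_j\mu^{-d}$, with $d$ independent of $j$. Take a smooth even function $\zeta$ that vanishes near $0$ and equals $1$ outside $(-1,1)$. Put
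$$\mathcal Lf=\sum_{k\ne0}\frac{\zeta(|k|^\tau k\cdot\varpi/\gamma)}{i\,k\cdot\omega}\,\hat f_k\,e^{ik\cdot\theta}.$$
If $f$ is tempered, the modes $|k|>\mu^{-\sigma_0}$ contribute a negligible amount. For the other modes the cutoff is $1$ and (3.1) applies. So $\mathcal Lf$ is tempered with exponent $d+4$, whatever power $\gamma$ is. Moreover $f-\langle f\rangle-\omega\cdot\partial_\theta\mathcal Lf$ is flat on $\mathcal C$, meaning that it vanishes there to infinite order.

Let $u=1/r$. For $j=3,\dots,99$ in turn, apply the time-one map of $\pm u^j\mathcal Lf_j$, where $f_j(\theta,I,p)$ is the current coefficient of $u^j$. Since $\partial_r=-u^2\partial_u$, the correct sign replaces $f_j$ by its average plus a flat term and leaves lower orders unchanged. These maps are defined for $u\le\mu^C$, commute with $\mathsf R$, and are $\lesssim u^3$ from the identity. We obtain
$$H=Z(I,p,u)+(\text{terms flat on }\mathcal C)+O(u^{100}),\qquad Z=\mathsf h+\frac{p^2}{2m}-\kappa u+O(u^2),$$
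with moderate bounds on any fixed number of derivatives.

Using a regularized distance, multiply the flat terms by a cutoff that equals $1$ for $\operatorname{dist}(I,\mathcal C)\le\sqrt u$ and $0$ for $\operatorname{dist}(I,\mathcal C)\ge C\sqrt u$. The resulting Hamiltonian $\tilde H$ satisfies $|D^j(\tilde H-Z)|\lesssim u^{100-j}$ for $j\le100$. It equals $H$ wherever $\operatorname{dist}(I,\mathcal C)\le\sqrt u$.

**Step 2: $p$ as time.** Put $w=p^2/2m-E(I)$. For small $w>0$, solving $\tilde H=-1$ gives
$$r=\frac\kappa w+r_1(I,p)+F(\theta,I,p).$$
The function $r_1$ is smooth across $w=0$, with moderate bounds, and $|D^jF|\lesssim w^{97-j}$ for $j\le13$. With $p$ as time, $r$ is the Hamiltonian for $(\theta,I)$.

For $0\le p\le p_0$, remove the integrable part by setting
$$\theta=\theta'+\int_p^{p_0}\big(\kappa w^{-2}\omega-\nabla r_1\big)\,dp',\qquad \nabla_i=\mu^{-e_i}\partial_{I_i}.$$
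The $j$-th derivatives of this integral are $\lesssim w^{-2-j}$. So the remaining Hamiltonian, which is $F$ written in the variables $(\theta',I)$, has derivatives up to order 13 that are $\lesssim w^{40}$. Extend it by zero to $w\le0$.

Its flow $\Omega$ from $p=p_0$ to $p=0$ is symplectic and is $\lesssim p_0^{80}$ from the identity in $C^{12}$. Along a solution, Gronwall's inequality gives $|I(p)-I(0)|\le\max(w,0)^2$.

On the section $\{p=p_0\}$ define
$$\iota^+(\theta,I)=\Omega^{-1}(\theta+B(I),I),\qquad B=\omega\int_{p_0}^\infty\kappa w^{-2}dp+\int_0^{p_0}\nabla r_1\,dp .$$
The function $B$ is smooth across $E=0$. For $E<0$ we have $\int_0^\infty\kappa w^{-2}dp=T/2$. So the $\tilde H$-orbit of $\iota^+(\theta,I)$ reaches $p=0$ at $(\theta+\Theta/2,I)$, and by reversibility it continues to $\iota^-\mathcal T(\theta,I)$. For $E\ge0$ it has $w\to0$ as $p\to\sqrt{2mE}$.

Under the hypotheses of 2 or 3, the whole orbit satisfies $\operatorname{dist}(I(p),\mathcal C)\le(2w)^{2/3}+w^2<\sqrt u$. It is therefore an orbit of $H$. On the sections themselves $\tilde H=H$, because $\gamma$ is so small that $\mathcal C$ is $p_0^2$-dense. ∎

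## 5. The close passage

A *leg* is a $C^2$ symplectic diffeomorphism $\Psi$ between open subsets of $\mathcal N$ with the following property. A collision-free orbit leads from $\iota^-z$ to $\iota^+\Psi z$, in a time that depends continuously on $z$.

If $\Psi$ is a leg, so is its mirror $\Psi^*=\mathsf R\Psi^{-1}\mathsf R$. If $\Psi_1$ and $\Psi_2$ are legs, then $\Psi_2\mathcal T\Psi_1$ is a leg wherever Proposition 4.1(2) applies.

Let $X=\omega\cdot\partial_\theta$. Up to sign, this is the Hamiltonian vector field of $E$. Let $\mathcal N_0\subset\mathcal N$ be defined by $|y|\le1$, $|G-G_0|\le\eta/2$ and $|E|\le p_0^2/16m$.

**Proposition 5.1.** *There are a compact set $\mathcal Z\subset\mathcal N_0$, a moderate number $\Lambda$, and a leg $\Psi_0$ with the following properties. The leg is defined on a $\mu^C$-neighbourhood of $\mathcal Z$, and it and its inverse have moderate $C^{11}$ bounds. The function $E\circ\Psi_0$ vanishes on $\mathcal Z$. Every $X$-orbit segment in $\mathcal N_0$ of duration $\Lambda$ meets $\mathcal Z$.*

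*Proof.* Fix $R$ large and independent of $\mu$. For $R\le r\lesssim1$, (4.1) gives
$$\dot I=O(r^{-3}),\qquad \dot\theta=\omega(I)+O(r^{-2}),\qquad \dot p=-\kappa r^{-2}+O(r^{-3}).$$

*Inward motion.* Start from $\iota^-(\theta+s\omega(I_*),I_*)$, with $0\le s\le\Lambda$. Until $r=R$, as in (2.4),
$$|p|\asymp r^{-1/2},\qquad I=I_*+O(r^{-3/2}),\qquad \int r^{-3/2}dt=O(|\log\mu|). \tag{5.1}$$
Lift the angles to $\mathbb R$. The quantity $g-\varpi_g(I_*)\ell$ has derivative $O(\mu^4r^{-3/2}+r^{-2})$. Initially it is independent of $s$ up to $o(1)$. At $r=R$ it is therefore independent of $s$ up to $O(R^{-1/2})+o(1)$.

Each orbit changes $\ell$ by a moderate amount. So for a suitable moderate $\Lambda$, the value of $\ell$ at $r=R$ sweeps an interval of length $\mu^{-5}$ as $s$ varies. Since $|\varpi_g|\asymp\mu^4$, the angle $g$ moves slowly around the whole circle. Some part of the path thus satisfies the hypotheses of Proposition 2.3.

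*Motion in $r\le R$.* Use the original scaled core variables and Cartesian variables for $x$. Away from collisions between the three clusters, the vector field is $\mu^{-3}\omega_c\cdot\partial_{\theta_c}$ plus a field with uniformly bounded derivatives.

Over bounded times, the cluster variables follow the three-body problem of Section 2 up to $O(\mu)$. The action $G_c$ changes by $O(\mu^3)$. The leading term of $\dot y$ has zero mean in the fast angle $\theta_c$, so one integration by parts shows that $y$ changes by $o(1)$.

Proposition 2.3 therefore gives a path of collision-free orbits that return to $r=R$ with actions inside $D$. On return, $E$ runs between $\pm R^{-5/4}+o(1)$.

*Outward motion.* Follow these orbits until $p=2p_0$ or $r=p_0^{-3}$. The actions change by $O(R^{-3/2})$. So the final value of $E$ is continuous along the path and changes sign.

Where this value is at most $p_0^2/16m$ in absolute value, the orbit goes on to cross $\iota^+(\mathcal N)$. This defines $\Psi_0$, and $E\circ\Psi_0$ differs from that value by $O(p_0^3)$. Hence $E\circ\Psi_0$ has a zero on the segment. Let $\mathcal Z$ be the closure of the set of zeros obtained in this way. For these orbits, the estimates (5.1) also hold on the way out.

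*Derivatives.* In $r\ge R$, write a tangent vector as $(\xi,\xi')$, with components $\xi$ along $(\theta,r)$ and $\xi'$ along $(I,p)$. Then
$$|\dot\xi|\le C|\xi'|+Cr^{-3}|\xi|,\qquad |\dot\xi'|\le Cr^{-3}(|\xi|+|\xi'|).$$
So $|\xi|+r^{3/2}|\xi'|$ has logarithmic derivative $O(r^{-3/2})$. By (5.1), the linearized flow between any two times of the passage is moderate.

The passage time is moderate, so variation of constants gives moderate higher derivatives on a $\mu^C$-neighbourhood. The sections are crossed with $|\dot p|\gtrsim1$. The bounds on $\Psi_0^{\pm1}$ follow. ∎

## 6. Transverse connections between tori

For a leg $\Psi$ write $a=E\circ\Psi$. A point $z$ is a *connection* of $\Psi$ if
$$E(z)=a(z)=0,\qquad Xa(z)\ne0,$$
and the actions of both $z$ and $\Psi z$ are typical points of $\mathcal C$. Since $Xa=\pm\{E,E\circ\Psi\}$, the point $\mathsf R\Psi z$ is then a connection of $\Psi^*$.

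The zeros in Proposition 5.1 may all be degenerate. We obtain transversality by joining two passages with a long excursion.

**Lemma 6.1 (gluing).** *Let $\Psi$ be a leg, and let $z_i=(\theta_i,I_*)$, $i=1,2$, be points with $-2\delta\le E(I_*)\le-\delta$. Put $A_i=|Xa(z_i)|$. Assume:*

*(i) $A_i\ge\delta^{1.1}$, $\ A_i\ge\delta^{0.2}|\partial_\theta a(z_i)|$ and $|a(z_i)|\le\delta^{0.2}A_i^2$;*

*(ii) $\theta_1+\theta_2=\Theta(I_*)+s_*\omega(I_*)$ in $\mathbb T^n$;*

*(iii) $\operatorname{dist}(I_*,\mathcal C)\le\delta^{0.9}$, and the part of $\{E=0\}\setminus\mathcal C$ within $\delta^{0.05}$ of the action of $\Psi z_i$ has measure at most $\delta^{q/30}$.*

*Let $M$ bound $|s_*|$, $1/\mu$, the constants in (3.2), and the $C^2$ norms of $\Psi$ and its inverse, with $\Psi$ defined on the balls of radius $1/M$ about the $z_i$. If $\delta\le M^{-C_n}$, then $\Psi\mathcal T\Psi^*$ has a connection $z$ such that $\mathcal T\Psi^*z$ is within $\delta^{0.05}$ of $z_2$.*

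*Proof.* Here $C_n$ denotes constants that depend only on $n$. The implied constants in this proof are powers of $M$, hence at most $\delta^{-0.01}$.

Write $\omega_*=\omega(I_*)$. Keeping $\varpi$ fixed and varying $E$ gives a curve $I(s)$ with $\Theta(I(s))=\Theta(I_*)+s\omega_*$ and $I'(s)=O(\delta^{5/2})$. For $|s_i|\le\delta^{0.1}A_i$,
$$a\big(\theta_i+s_i\omega_*,\,I(s_*+s_1+s_2)\big)=s_i\,Xa(z_i)+O(\delta^{0.2}A_i^2).$$
By the Poincaré–Miranda theorem, both expressions vanish for some $(s_1,s_2)$. We obtain zeros $z_1',z_2'$ of $a$ with $\mathcal T\mathsf Rz_1'=z_2'$. At these points $|Xa|\asymp A_i$ and $|\partial_\theta a|\le2\delta^{-0.2}A_i$.

Put $a_1=a$ and $a_2=a\circ\mathcal T\mathsf R$. We have $\nabla\Theta=-T'(E)\,\omega\otimes\omega+O(\delta^{-3/2})$, with $T'\asymp\delta^{-5/2}$. Hence, by (i),
$$\{a_1,a_2\}(z_1')=\pm T'(E)\,Xa(z_1')\,Xa(z_2')+O\big((\delta^{-1.9}+\delta^{-1.3})A_1A_2\big).$$
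The first term dominates, and the bracket has absolute value at least $2$. The $C^2$ norm of $a_2$ is $O(\delta^{-5})$. So $|\{a_1,a_2\}|\ge1$ on the ball of radius $2\delta^{10}$ about $z_1'$.

Let $\Sigma$ be the part of $\{a_1=a_2=0\}$ in the ball of half that radius. It is a manifold of dimension $2n-2$ and volume at least $\delta^{C_n}$.

Flow $\Sigma$ along the Hamiltonian field of $a_1$ for time $\delta^{20}$. Since $a_2$ is strictly monotone along this flow, the flow-out is injective, with Jacobian at least $\delta^3$. The flow preserves the action $I\circ\Psi$. By (iii), the points of $\Sigma$ where this action is not typical have volume at most $\delta^{q/30-C_n}$. The flow of $a_2$ gives the same bound for the action $I\circ\Psi\mathcal T\mathsf R$.

For $q$ large, some $z'\in\Sigma$ therefore has both actions typical. By (iii), Proposition 4.1(2) applies near $\mathsf Rz'$. Then $z=\mathsf R\Psi z'$ is the required connection. ∎

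We now fix the remaining parameters. Let $\delta$ be a power of $\mu$ that is very high compared with the moderate bounds of Proposition 5.1. Put $\gamma=\delta^q$, and then take $\mu$ small. This order of choices is allowed because the exponents in those bounds do not depend on $\gamma$.

**Proposition 6.2.** *The leg $\Psi_0\mathcal T\Psi_0^*$ has a connection.*

*Proof.* Let $a=E\circ\Psi_0$ and $\mathcal S=\mathcal N_0\cap\{-2\delta\le E\le-\delta\}$. The slab $\mathcal S$ has volume comparable to $\delta$. The maps $\mathsf R$ and $\mathcal T$ and the flow of $X$ preserve both the slab and volume.

Call a point of $\mathcal Z\cap\mathcal S$ *bad* if
$$|Xa|<\delta^{1.1},\qquad\text{or}\qquad \delta^{1.1}\le|Xa|<\delta^{0.2}|\partial_{\theta_i}a|\ \text{ for some }i.$$
The volume swept by the bad points under $X$ during $[-\Lambda,\Lambda]$ is at most
$$2\Lambda\int_{\rm bad}\frac{|Xa|}{|da|}\,d\mathrm{Area}.$$
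We have $|da|\gtrsim1$, so $\mathcal Z$ has moderate area. Bad points of the first kind therefore contribute $\lesssim\delta^{1.1}$.

For the second kind, fix $i$. The integral is at most $\delta^{0.2}$ times the volume of the projection of these points along $\theta_i$, counted with multiplicity. At each of them $|\partial_{\theta_i}a|>\delta^{0.9}$.

Suppose a $\theta_i$-segment of length $\delta^{0.1}$ contained eleven of these points. Rolle's theorem and the $C^{11}$ bound would give $|\partial_{\theta_i}a|\lesssim\delta$ on it, which is impossible. So the multiplicity is $O(\delta^{-0.1})$, and the contribution is $\lesssim\delta^{0.2}\delta^{-0.1}\delta=\delta^{1.1}$.

The swept volume is thus $o(\delta)$. Choose $z\in\mathcal S$ such that neither $\mathsf Rz$ nor $\mathcal Tz$ is swept. By Proposition 5.1, their $X$-orbits meet $\mathcal Z$ within time $\Lambda$, at points $z_1,z_2$ that are not bad.

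These points satisfy (i), for the maximum norm, and (ii) with $|s_*|\le2\Lambda$. Condition (iii) holds because $\{E=0\}\setminus\mathcal C$ has measure $\lesssim\delta^q$. Apply Lemma 6.1. ∎

From now on $\mu$ and $\gamma$ are fixed, and $\delta$ denotes a new parameter tending to zero.

**Lemma 6.3 (doubling).** *Let $z_0$ be a connection of a leg $\Psi$. For all small $\delta$, the leg $\Psi\mathcal T\Psi^*$ has a connection $z$ with $\mathcal T\Psi^*z$ within $2\delta^{0.05}$ of $z_0$. Its middle excursion reaches $r\asymp1/\delta$.*

*Proof.* Write $z_0=(\theta_0,I_0)$. Let $I_\delta$ be the nearby action with $E=-\delta$ and $\varpi=\varpi(I_0)$. Choose $v\in2\theta_0+2\pi\mathbb Z^n$ at bounded distance from $\Theta(I_\delta)$.

By (3.2), there is $I_*=I_\delta+O(\delta^{3/2})$ with $E=-\delta$ and $\omega(I_*)$ parallel to $v$. Then $v=\Theta(I_*)+s_*\omega(I_*)$ with $s_*=O(1)$.

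Take $z_1=z_2=(\theta_0,I_*)$. We have $a(z_i)=O(\delta)$, and $A_i$ is bounded below, so (i) and (ii) hold. Condition (iii) follows from (3.3). Apply Lemma 6.1. ∎

## 7. Proof of Theorem A

### Part (a)

Start with the orbit segment of the connection in Proposition 6.2. Lemma 6.3 gives a connection whose segment ends with an arbitrarily close copy of this one, preceded by an arbitrarily long excursion. Applied to the mirror leg, it adds such an excursion in the future instead.

Alternate these two operations, with excursion sizes tending to infinity. At each stage, mark the point of $\iota^-(\mathcal N)$ where the copy of the first segment begins. Choose nested closed balls about the marked points, with radii tending to zero, so small that every orbit from the $j$-th ball closely follows the $j$-th segment.

The orbit of their common point exists for all time and has no collision. In both time directions it makes arbitrarily long excursions. Between them it crosses $\iota^\pm(\mathcal N)$, where all distances are bounded. So it is oscillatory in the past and in the future.

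At each stage we may choose between two very different excursion sizes, with disjoint balls. This gives uncountably many points. Each reduced orbit meets the section only countably often, so (a) follows.

### Part (b)

We use only the countably many legs that are compositions of $\Psi_0$, $\Psi_0^*$ and $\mathcal T$. Let $\mathcal A\subset\{E=0\}$ be the set of actions of their connections. It is nonempty. By mirror symmetry it also contains the final actions of these connections.

Let $z_0=(\theta_0,I_0)$ be a connection. Since $Xa\ne0$, the manifold $\{E=a=0\}$ is locally parametrized by the action in $\{E=0\}$ and $n-1$ angles. The same holds with the final action in place of the initial one. By (3.3), its points within $\rho$ of $z_0$ that are not connections have measure $O(\rho^q)$. Fubini's theorem gives
$$\operatorname{meas}\big(B(I_0,\rho)\cap\{E=0\}\setminus\mathcal A\big)=O(\rho^{q-n})\qquad\text{for every }I_0\in\mathcal A. \tag{7.1}$$

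**Lemma 7.1.** *Let an open set $\mathcal O\subset\mathcal N$ carry a $C^1$ foliation by curves transverse to $\{E=0\}$. For almost every $z\in\mathcal O\cap(\mathbb T^n\times\mathcal A)$, the leaf through $z$ contains points $z'$, arbitrarily close to $z$, such that:*

* *Proposition 4.1(2) applies to $z'$;*
* *$\Psi\mathcal Tz'\in\mathbb T^n\times\mathcal A$ for some leg $\Psi$;*
* *the image of the leaf is transverse to $\{E=0\}$ at that point.*

*Proof.* Work in a compact foliation box and fix $\varepsilon>0$. Let $Y$ be the set of $z\in\mathbb T^n\times\mathcal A$ in the box for which there is no such $z'$ with $|E(z')|<\varepsilon$. Fix $I_0\in\mathcal A$, and a connection $z_0$ of a leg $\Psi$ with this action.

Take a leaf through a point of $\{E=0\}$ with $|I-I_0|\le\delta$, and consider its arc $-2\delta\le E\le-\delta$. Proposition 4.1(2) applies on this arc. Parametrize its image under $\mathcal T$ by $T(E)$. The parameter interval has length comparable to $\delta^{-3/2}$, and the tangent vector is $(\omega(I_0),0)+O(\delta)$. So the image follows a straight segment of length $\delta^{-1/2}$ to within $O(\delta^{1/2})$.

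A linear flow with Diophantine exponent $n$ becomes $\rho$-dense in time $O(\rho^{-n})$ [BGW]. Put $\rho=\delta^{1/(4n)}$. The image then passes within $2\rho$ of $z_0$. Since $Xa(z_0)\ne0$, it crosses $\{a=0\}$ transversally within $O(\rho)$ of $z_0$.

If the leaf passes through a point of $Y$, the final action at this crossing lies outside $\mathcal A$. By (7.1), such points of $\{a=0\}$ have measure $O(\rho^{q-n})$. We recover the point of $Y$ by applying $\mathcal T^{-1}$ and projecting along the leaves. This map has Jacobian $O(\delta^{-5n})$. For $q$ large, therefore,
$$\operatorname{meas}\big(Y\cap\{|I-I_0|\le\delta\}\big)=o(\delta^{n-1}).$$
This holds for every $I_0\in\mathcal A$. By the Lebesgue density theorem, $Y$ is null. Now let $\varepsilon\to0$ along a sequence. ∎

Each correspondence $z\mapsto\Psi\mathcal Tz'$ extends to a local $C^1$ diffeomorphism of $\{E=0\}$. The map $\Psi\mathcal T$ carries the foliation to another transverse foliation. Countably many such local maps cover all cases, and they preserve null sets.

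So for almost every $z\in\mathcal O\cap(\mathbb T^n\times\mathcal A)$, Lemma 7.1 can be applied indefinitely, with $|E(z')|\to0$. Nested closed arcs then give a point of the original leaf whose orbit is oscillatory in the future.

Finally, take a connection $z_0$ of a leg $\Psi$. Foliate a neighbourhood of $\Psi z_0$ by the images of the $X$-orbits near $z_0$. This foliation is transverse to $\{E=0\}$ because $Xa(z_0)\ne0$. Its leaves correspond to the points of $\{a=0\}$ near $z_0$.

Within distance $\rho$ of $z_0$, the points of $\{a=0\}$ with $E>0$ have measure comparable to $\rho^{2n-1}$. By (3.3) and (7.1), those with initial action outside $\mathcal C$ or final action outside $\mathcal A$ have measure $O(\rho^{q-n})$.

Hence a set of leaves of positive measure have initial action in $\mathcal C\cap\{E>0\}$ and contain a point that is oscillatory in the future. By Proposition 4.1(3) and reversibility, body 2 arrives from infinity with positive speed on these orbits.

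Projection along the leaves is Lipschitz, so these points have positive $(2n-1)$-dimensional Hausdorff measure. The flow and the rotations add two dimensions, and $2n+1=4N-7$. This proves (b). ∎
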